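\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\h}{\hbar}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\ord}{ord}

\begin{document}

{\large \bfseries Quantum curves for spectral curves of arbitrary genus}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\em Abstract.} Do and Manescu proved that the partition function for hypermaps satisfies a differential equation that quantises the curve $y^a-xy+1=0$. We extend this result to plane curves of any genus, which may be singular and may be algebraic in $x$ or $e^x$ and in $y$ or $e^y$. The non-perturbative wave function of the topological recursion is annihilated by a differential or difference operator with an explicitly bounded Newton polygon. The semi-classical limits of all annihilating operators form an ideal, whose colength in the ideal of the curve we compute. It follows that the curve can be quantised without apparent singularities precisely when it is smooth. For generic curves we obtain an operator with the classical Newton polygon, which extends recent genus one theorems of Guo and Zhang to all genera.

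\medskip\hrule

\section{Introduction}

The topological recursion of Eynard and Orantin attaches a family of multidifferentials to a plane curve $A=0$, called the spectral curve~\cite{EO}. For suitable curves, these count maps, branched covers of the sphere, or holomorphic curves in toric Calabi--Yau threefolds. Their integrals can be assembled into a single series $\psi$, called the wave function. Gukov and Su{\l}kowski proposed that $\psi$ is annihilated by an operator in $\wh x=x$ and $\wh y=\h\,\partial_x$ that reduces to $A$ as $\h\to0$~\cite{GS}. Such an operator is known as a quantum curve.

Do and Manescu showed that $\wh y^a-\wh x\wh y+1$ annihilates the partition function for $a$-hypermaps~\cite{DM}, which was later identified with the wave function of $y^a-xy+1=0$~\cite{DOPS}. Bouchard and Eynard then treated all smooth curves in $\C^2$ whose Newton polygon has no interior point~\cite{BE17}. For nodal curves and in positive genus, the equations found in~\cite{IS,Iw,EG,MO} have apparent singularities. The most general result of this kind is due to Eynard, Garcia-Failde, Marchal and Orantin, who handle curves in $\C^2$ with simple ramification, distinct branch points and generic ramified poles~\cite{EGMO}. Curves that are algebraic in $e^x$ or $e^y$ have been studied one family at a time, in genus zero~\cite{We,HS1} and recently in genus one~\cite{GZ,HS2}. In particular, Guo and Zhang conjecture that a canonical specialisation of the wave function has no apparent singularities. They prove this for Weierstrass curves and for the mirror curves of local toric weak del Pezzo surfaces~\cite{GZ}.

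In this paper, each of $x$ and $y$ may be either {\em algebraic} or {\em logarithmic}. We write $X=x$ or $X=e^x$ accordingly, and define $Y$ in the same way. Let $R$ be the ring $\C[X,Y]$, with $X^{-1}$ adjoined if $x$ is logarithmic and $Y^{-1}$ adjoined if $y$ is. An irreducible $A\in R$ defines a curve $C$ of some geometric genus $\g$. Our only substantial hypothesis concerns the zeroes of $\dd x$ and is stated in Section~\ref{sec:tr}. It allows ramification points of any order, coinciding branch points, and all singularities with smooth branches.

Substituting $\wh x$ and $\wh y$ produces operators $\wh X$ and $\wh Y$. Let $\D$ be the algebra of finite sums $\sum c_{ij}(\h)\,\wh X^i\wh Y^j$ with $X^iY^j\in R$ and $c_{ij}\in\Lambda=\C[[\h]]$. The {\em semi-classical limit} of an operator is its image in $\D/\h\D=R$. Let $\Delta$ be the convex hull of the exponents of $A$, together with the points obtained from them by lowering exponents of algebraic variables towards zero. Suppose that $\Delta$ has $\iota$ interior lattice points and $b$ other lattice points.

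Our first theorem asserts that a quantum curve always exists.

\begin{theorem}\label{th:exist}
The wave function $\psi$ is annihilated by an operator in $\D$ that is supported on the polygon $\Delta+[0,\iota]\times\{0\}$ and has semi-classical limit $c(X)\,A(X,Y)$, where $c$ is a non-zero polynomial of degree at most $\iota$.
\end{theorem}

The second theorem explains the extra factor. The leading term of $\psi$ involves a theta function, whose zeroes form a divisor $Z$ of degree $\g$. For $s\in C$, let $\nu_s$ be the number of points of $Z$ lying over $s$, counted with multiplicity. Let $\delta_s$ be the delta invariant of $C$ at $s$, which is $0$ at a smooth point and $1$ at a node.

\begin{theorem}\label{th:limit}
The semi-classical limits of the operators in $\D$ that annihilate $\psi$ form the ideal $A\cdot\mathcal J$, where $R/\mathcal J$ is supported on $C$ and
\[
\dim_\C\,(R/\mathcal J)_s=\delta_s+\nu_s\qquad\text{for every } s\in C.
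\]
The same ideal arises if one admits infinite series $\sum_m\h^m\wh A_m$ with $\wh A_m\in\D$.
\end{theorem}

So for a rational curve, the Gukov--Su{\l}kowski proposal holds with polynomial corrections if and only if $C$ is smooth. In positive genus, $\psi$ depends on a parameter $w\in\Lambda^\g$, which we may tune so that the zeroes of $\psi$ sit at poles of $\dd x$ to all orders in $\h$. Section~\ref{sec:can} carries this out, passing to a limit when necessary. We call the result a {\em canonical wave function} $\psi_*$. In genus zero, it is just $\psi$.

\begin{theorem}\label{th:can}
Let $\psi_*$ be a canonical wave function.
\begin{enumerate}
\item[(a)] Some $\wh A\in\D$ with semi-classical limit exactly $A$ annihilates $\psi_*$ if and only if $C$ is smooth.
\item[(b)] If $\g=\iota$, then there is such an operator supported on $\Delta$.
\item[(c)] Suppose that $\g=\iota$, that $x$ and $y$ are logarithmic, and that $C$ has $b$ punctures, all of which are poles of $\dd x$. Write $A=\sum A_{ij}X^iY^j$. For the base divisor~\eqref{eq:base}, there are $\g$ series $c_{ij}\in\h\Lambda$ such that
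\[
\bigg[\sum_{(i,j)\in\Delta}A_{ij}\,e^{i\wh x+j\wh y}+\sum_{(i,j)\text{ \rm interior}}c_{ij}(\h)\,e^{i\wh x+j\wh y}\bigg]\psi_*=0.
\]
\end{enumerate}
\end{theorem}

The condition $\g=\iota$ holds for a generic curve with polygon $\Delta$. Part~(c) applies to the mirror curve of every toric Calabi--Yau threefold, for generic moduli and framing. Parts~(b) and~(c) establish the canonical quantum curve conjecture~\cite[Conjecture~1]{GZ} in all genera, for our choice of specialisation. That choice is left open in~\cite{GZ} for $\g\geq2$. Their further conjectures on Wilson loops and the Nekrasov--Shatashvili limit are not addressed here.

The proofs rest on a local statement: near a ramification point, the wave function lies in a $\D$-module generated by the solution of a non-singular differential equation. We deduce this from a local version of the linear systems in~\cite{BE17,EGMO}. Related regularity statements at simple ramification points appear in~\cite{EGMO,HS2}. The global argument is a dimension count in the tradition of Burchnall--Chaundy and Krichever~\cite{BC,Kr}. The idea of viewing a quantum curve as a module goes back at least to~\cite{DHS}; see also~\cite{KS}.

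The remaining sections are arranged as follows.
\begin{itemize}
\item Section~\ref{sec:def} recalls the properties of the topological recursion that we need and defines the wave function.
\item Section~\ref{sec:local} describes the wave function near each point of the curve.
\item Section~\ref{sec:global} proves Theorems~\ref{th:exist} and~\ref{th:limit}.
\item Section~\ref{sec:app} proves Theorem~\ref{th:can} and returns to the enumeration of hypermaps.
\end{itemize}

\section{Topological recursion and quantum curves}\label{sec:def}

\subsection{Topological recursion}\label{sec:tr}

{\bf Input.} Assume that $X$ and $Y$ are non-constant on $C$. Let $\Sigma$ be the compact Riemann surface of $C$, with a symplectic basis of cycles $\mathcal A_j,\mathcal B_j$. The poles of $\dd x$ and $\dd y$ are called {\em punctures}, and their complement $\Sigma^\circ$ is the normalisation of $C$. Throughout the paper, we assume that each zero $q$ of $\dd x$ is of one of three types.
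\begin{itemize}
\item A {\em ramification point}: $q\in\Sigma^\circ$ and $\dd y(q)\neq0$. The zero may have any order.
\item A {\em Bessel point}: the zero is simple, and $y$ is algebraic with a simple pole at $q$.
\item A pole of $y\,\dd x$, where $y$ is algebraic. As in~\cite{EGMO}, the recursion takes no residue at such a point.
\end{itemize}
If $y$ is logarithmic, a puncture at which $\dd x$ is holomorphic is called a {\em vital point}. Let $\mathcal R$ be the set of all ramification, Bessel and vital points.

{\bf Base cases.} We take $\omega_{0,1}=y\,\dd x$ and $\omega_{0,2}=B$, the fundamental bidifferential with vanishing $\mathcal A$-periods. Thus $\oint_{\mathcal B_j}B=2\pi\ii\,\dd u_j$, where the $\dd u_j$ are the normalised holomorphic differentials. Their period matrix is denoted by $\tau$.

{\bf Output.} The recursion produces symmetric meromorphic multidifferentials $\omega_{g,n}$ for $2g-2+n>0$. Put $\omega_n=\sum_{g\geq0}\h^{2g-2+n}\omega_{g,n}$. We use only the following three properties.
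\begin{enumerate}
\item[(T1)] For $2g-2+n>0$, the poles of $\omega_{g,n}$ in each variable lie in $\mathcal R$, and vital points occur only if $n=1$. All residues and $\mathcal A$-periods vanish.
\item[(T2)] Let $q$ be a ramification point of index $r$, and let $t_1,\ldots,t_r$ be the points near $q$ with $x(t_j)=\xi$. For $1\leq k\leq r$ and any further points $z_I$, the expression
\[
\frac{1}{(\dd\xi)^k}\sum_{\substack{J\subseteq\{1,\ldots,r\}\\|J|=k}}\ \sum_{\pi\vdash J}\ \sum_{\bigsqcup_{P\in\pi}I_P=I}\ \prod_{P\in\pi}\omega_{|P|+|I_P|}(t_P,z_{I_P})
\]
is holomorphic at $\xi=x(q)$. Here $\pi$ runs over set partitions and the $I_P$ may be empty. At a Bessel point the same holds with $r=2$, except that a simple pole is permitted for $k=2$.
\item[(T3)] At a vital point $q$, put $t=x-x(q)$, $\mu=\ord_qY$ and $\mathcal S(v)=\frac{2}{v}\sinh\frac v2$. Then the differential $\h\,\omega_1-\mu\,\big(\mathcal S(\h\partial_x/\mu)^{-1}\log t\big)\,\dd x$ is holomorphic at $q$.
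\end{enumerate}
Property (T2) is the system of abstract loop equations. Together with (T1), it holds for the recursions of Eynard--Orantin and Bouchard--Eynard~\cite{EO,BE13}; see~\cite{BBCCN} and~\cite[Theorem~2.17]{BBCKS}. If there are vital points, one uses the logarithmic recursion of~\cite{ABDKS}, which satisfies the same loop equations and imposes (T3). Our theorems hold for any family with these three properties.

We also need some facts about $\Delta$. Put $\alpha_q=-\ord_qX$ if $x$ is logarithmic and $\alpha_q=\max(-\ord_qX,0)$ if $x$ is algebraic. Define $\beta_q$ from $Y$ in the same way, and set
\[
h_q=\max_{(i,j)\in\Delta}(i\alpha_q+j\beta_q),\qquad E_\Delta=\sum_qh_q\,q.
\]
After a generic translation of the algebraic coordinates, $\Delta$ is the Newton polygon of $A$. By the Newton--Puiseux theorem, the non-zero vectors $-(\ord_qX,\ord_qY)$ are then outward normals to the edges of $\Delta$, and those belonging to one edge sum to a vector as long as that edge. At punctures, these vectors equal $(\alpha_q,\beta_q)$. The others belong to edges on the coordinate axes. Pick's formula and Baker's inequality therefore give
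\begin{equation}\label{eq:pick}
\deg E_\Delta=2\operatorname{Area}(\Delta)=2\iota+b-2\qquad\text{and}\qquad\g\leq\iota.
\end{equation}

\subsection{Wave functions}

Fix a {\em base divisor} $\Pi=\sum\lambda_q\,q$ of degree one, with complex coefficients, supported on the poles of $\dd x$. The usual choice is a single pole. Fix a generic point $z_0$ and a complex chain with boundary $z_0-\Pi$. For $z$ in the universal cover $\widetilde\Sigma$, append a path from $z_0$ to $z$ to obtain a chain $\gamma$. Put $u(z)=\int_\gamma\dd u$, and put $\gamma_\ell=\gamma+\sum\ell_j\mathcal B_j$ for $\ell\in\Z^\g$.

The unstable terms contribute a factor $\phi=e^{S/\h}\chi$, where $\dd S=y\,\dd x$ and
\begin{equation}\label{eq:chi}
\partial_x\log\chi(z)=\lim_{t\to z}\left[\frac{\int_\gamma B(t,\,\cdot\,)}{\dd x(t)}-\frac1{x(t)-x(z)}\right].
\end{equation}
In a local coordinate, one checks that $\dd\log\chi$ has at most a simple pole at each $q$, with residue $-\lambda_q-\frac12\ord_q\dd x$. If $\Pi$ is a point $p$ and $\gamma$ is a path, then $1/\chi$ is the prime form $E(z,p)$ multiplied by $\sqrt{\dd x(z)}$. Define
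\[
\psi_\ell=\phi\,\exp\bigg[2\pi\ii\,\ell\cdot u(z)+\sum_{2g-2+n>0}\frac{\h^{2g-2+n}}{n!}\int_{\gamma_\ell}\!\cdots\!\int_{\gamma_\ell}\omega_{g,n}\bigg],
\]
where $n\geq1$ in the sum. The {\em wave function} with parameter $w\in\Lambda^\g$ is
\[
\psi=\sum_{\ell\in\Z^\g}e^{\pi\ii\,\ell\cdot\tau\ell+2\pi\ii\,\ell\cdot w}\,\psi_\ell=\Theta\,\phi.
\]
This is the non-perturbative wave function of~\cite{EM,BoE}, with the theta characteristic absorbed into $\gamma$ and $w$. In genus zero, it is the usual perturbative one.

Each coefficient of $\h$ in $\Theta$ is a convergent sum and is meromorphic on $\widetilde\Sigma$. The leading coefficient is the Riemann theta function $\theta(w|_{\h=0}+u(z))$. We always assume that this is not identically zero, and write $Z$ for its divisor. Using (T1) and shifting the summation index gives
\begin{equation}\label{eq:qp}
\Theta(z+\mathcal A_j)=\Theta(z),\qquad\Theta(z+\mathcal B_j)=e^{-\pi\ii\tau_{jj}-2\pi\ii(w_j+u_j(z))}\,\Theta(z).
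\end{equation}
By equation~\eqref{eq:chi}, $\dd\log\chi$ is unchanged around $\mathcal A_j$ and gains $2\pi\ii\,\dd u_j$ around $\mathcal B_j$. Hence $\dd\log(\chi\Theta)$ is single-valued on $\Sigma$.

Operators act on series $f\phi$ by the following rules, where shifts are expanded by Taylor's formula.
\begin{equation}\label{eq:act}
\begin{aligned}
\wh y\,(f\phi)&=\big(yf+\h\,\partial_xf+\h f\,\partial_x\log\chi\big)\,\phi\\
e^{\pm\wh y}(f\phi)&=e^{\pm y}\exp\bigg[\sum_{n\geq2}\frac{(\pm\h)^n}{\h\,n!}\,\partial_x^{n-1}y\bigg]\frac{(f\chi)(x\pm\h)}{\chi(x)}\,\phi
\end{aligned}
\end{equation}
At leading order in $\h$, an operator multiplies by its semi-classical limit.

\section{The local structure of the wave function}\label{sec:local}

\subsection{Statement of the local result}

For each $q\in\Sigma$, fix a lift to $\widetilde\Sigma$, a branch of $\phi$ and a local coordinate $\zeta$. Put $\OO=\C[[\zeta]]$ and $\HH_q=\C((\zeta))[[\h]]\,\phi$. A {\em lattice of level $n$} is an $\h$-adically closed $\Lambda$-submodule $W\subseteq\HH_q$ such that $W\cap\h\HH_q=\h W$ and the reduction of $W$ modulo $\h$ is $\zeta^{-n}\OO\phi$.

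\begin{proposition}\label{pr:local}
There are lattices $W_q(n)$ of level $n$, increasing in $n$ and independent of $w$, such that $\psi\in W_q(0)$ and
\[
\wh X^i\wh Y^j\,W_q(n)\subseteq W_q(n+i\alpha_q+j\beta_q)\qquad\text{for all }X^iY^j\in R.
\]
Here $n=0$ for $q\in\Sigma^\circ$, $n\geq0$ at Bessel points, and $n\in\Z$ at the other punctures. For $q\notin\mathcal R$, we have $W_q(n)=\zeta^{-n}\OO[[\h]]\,\phi$.
\end{proposition}

The difficulty lies at the ramification points, where the pole order of $\Theta$ grows with the power of $\h$. We deal with these first.

\subsection{Ramification points}

Let $q$ be a ramification point. Translate $x$ so that $x=\zeta^r$ on a small disc $U$ around $q$, and write $\HH=\HH_q$. It is essential to study $\psi_\ell$ together with all of its insertions. For distinct points $z_I=(z_1,\ldots,z_n)$ of $U\setminus\{q\}$, define
\begin{align*}
H(z_I)&=\frac1{\dd x(z_1)\cdots\dd x(z_n)}\sum_{l\geq0}\frac1{l!}\int_{\gamma_\ell}\!\cdots\!\int_{\gamma_\ell}\omega_{n+l}(z_I,\,\cdot\,,\ldots,\,\cdot\,)-\delta_{n,1}\frac{y(z_1)}\h,\\
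\Psi(z_I)&=\psi_\ell\sum_{\pi\vdash I}\prod_{P\in\pi}H(z_P).
\end{align*}
These depend on $z$ through $\gamma_\ell$, and expanding at $z=q$ makes $\Psi(z_I)$ an element of $\HH$. Let $\F\subseteq\HH$ be the set of all of them, as $\ell$, $n\geq0$ and $z_I$ vary.

Call a subset of $\HH$ {\em bounded} if, for each $m$, the coefficients of $\h^m\phi$ in its elements have poles of bounded order. The set $\F$ is bounded. Indeed, each term in the coefficient of $\h^m$ involves at most $m$ differentials with $2g-2+n>0$, drawn from a finite list, and all other factors are holomorphic at $z=q$. For the same reason, $\F\subseteq\OO\phi+\h\HH$.

Let $e_k(\xi)$ be the $k$th elementary symmetric function of $y(t_1),\ldots,y(t_r)$, with $t_j$ as in (T2). It is holomorphic at $\xi=0$. Put
\[
\wh L=\sum_{k=0}^r(-\wh y)^{r-k}\,e_k(x).
\]

\begin{lemma}\label{lem:system}
Each $\Psi\in\F$ satisfies $\wh L\,\Psi=-\h\sum_{k=1}^r(-\wh y)^{r-k}\rho_k$. Here, each $\rho_k$ is the integral over a circle of a bounded family of $\C[[x,\h]]$-linear combinations of elements of $\F$.
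\end{lemma}

\begin{proof}
Write $\Psi=\Psi(z_I)$ and $x=x(z)$. The definitions and equation~\eqref{eq:chi} give
\[
\partial_xH(z_P)=H(z,z_P),\qquad\partial_x\log\psi_\ell=\frac y\h+\lim_{t\to z}\Big[H(t)-\frac1{x(t)-x}\Big].
\]
Expand $\Psi(t,z_I)$ according to the block that contains $t$. As $t\to z$, we obtain
\begin{equation}\label{eq:ope}
y(t)\,\Psi(z_I)+\h\,\Psi(t,z_I)=\frac{\h\,\Psi(z_I)}{x(t)-x}+\wh y\,\Psi(z_I)+O(x(t)-x).
\end{equation}

Take $0<|x|<\varepsilon$, where the disc $|\xi|\leq\varepsilon$ lies in $x(U)$ and contains no $x(z_i)$. For $J\subseteq\{1,\ldots,r\}$, put
\[
\Phi_J=\sum_{K\subseteq J}\h^{|K|}\,\Psi(t_K,z_I)\prod_{j\in J\setminus K}y(t_j),\qquad Q_k(\xi)=\sum_{|J|=k}\Phi_J.
\]
By symmetry, $Q_k$ is meromorphic on $|\xi|\leq\varepsilon$. Its only possible poles are $\xi=0$ and $\xi=x$, where the latter comes from $\int_{\gamma_\ell}B$. Now integrate $l$ of the spectator variables in (T2) along $\gamma_\ell$, divide by $l!$, and sum over $l$. The sum $Q_k$ is a combination of the resulting expressions, with coefficients independent of $\xi$ that come from the blocks containing no $t_j$. So $Q_k$ is holomorphic at $\xi=0$.

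Near $\xi=x$, label the sheets so that $t_1=z$ when $\xi=x$. Let $G_k(\xi,x)$ be the sum of those $\Phi_J$ with $|J|=k$ and $1\notin J$. It is holomorphic at $\xi=x$, so we may put $U_k=G_k(x,x)$. Note that $U_0=\Psi$ and $U_r=0$. Applying equation~\eqref{eq:ope} with $t=t_1$ to the terms with $1\in J$ gives
\[
Q_k(\xi)=G_k(\xi,x)+\frac{\h\,G_{k-1}(\xi,x)}{\xi-x}+\h\,\partial_xG_{k-1}(\xi,x)+O(\xi-x).
\]
The constant term of this Laurent series at $\xi=x$ is $U_k+\wh y\,U_{k-1}$. Hence the residue theorem yields
\begin{equation}\label{eq:sys}
U_k+\wh y\,U_{k-1}=\frac1{2\pi\ii}\oint_{|\xi|=\varepsilon}\frac{Q_k(\xi)\,\dd\xi}{\xi-x}=e_k(x)\,\Psi+\h\,\rho_k.
\end{equation}
The first term on the right comes from $K=\emptyset$, and $\h\rho_k$ collects the rest. On the circle, the points $t_K,z_I$ are distinct and $(\xi-x)^{-1}\in\C[[x]]$, so $\rho_k$ has the stated form. Eliminating $U_1,\ldots,U_{r-1}$ completes the proof.
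\end{proof}

Let $\E$ be the ring generated by $\C[[x,\h]]$ and $\wh y$. Since $y-y(q)$ is a local coordinate, $1,y,\ldots,y^{r-1}$ is a basis of $\OO$ over $\C[[x]]$. Also, $\psi_0=(1+O(\h))\,\phi$. So the elements $\wh y^j\psi_0$ with $0\leq j<r$ form a basis of $\HH$ over $\C((x))[[\h]]$, and
\[
W=\bigoplus_{j=0}^{r-1}\C[[x,\h]]\,\wh y^j\psi_0
\]
is a lattice of level $0$. Put $V_m=W+\h^m\HH$, so that $W=\bigcap_mV_m$.

Modulo $\h^m\HH$, both $W$ and $\OO[[\h]]\phi$ are finitely generated $\C[[x]]$-modules that span the same vector space over $\C((x))$. Therefore,
\begin{equation}\label{eq:open}
x^n\,\OO[[\h]]\,\phi\subseteq V_m\qquad\text{for $n$ sufficiently large in terms of $m$.}
\end{equation}
Let $V$ be any subspace containing some $V_m$. Within a bounded set, membership of $V$ is then a linear condition on finitely many Laurent coefficients. So $V$ is closed under coefficientwise convergent sums and integrals of bounded families, and the same is true of $W$. In particular, Lemma~\ref{lem:system} has the following consequence.
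\begin{equation}\label{eq:key}
\text{If $V$ is an $\E$-module containing $\F$ and some $V_m$, then $\wh L\,\F\subseteq\h V$.}
\end{equation}

\begin{lemma}\label{lem:regular}
The lattice $W$ is an $\E$-module and contains $\F$.
\end{lemma}

\begin{proof}
The symbol of $\wh L$ is $L(x,\eta)=\prod_j(y(t_j)-\eta)$. It vanishes at $\eta=y$, so $\wh L\HH\subseteq\h\HH$. Its derivative $L_\eta(x,y)$ vanishes to order exactly $r-1$ at $q$, so the vector field $v=L_\eta(x,y)\,\partial_x$ is holomorphic and non-zero there. For $f\in\C((\zeta))$, we have
\begin{equation}\label{eq:transport}
\wh L(f\psi_0)=f\,\wh L\psi_0+\h\,v(f)\,\psi_0+O(\h^2).
\end{equation}

We prove by induction on $m$ that $V_m$ is an $\E$-module containing $\F$. This holds for $V_1=\OO\phi+\h\HH$, so equation~\eqref{eq:key} gives $\wh L\psi_0\in\h V_1$. Assume the claim for some $m\geq1$. Then $\wh L\psi_0\in\h V_m\subseteq V_{m+1}$. Since $\pm\wh L$ is monic of order $r$, it follows that $\wh y^r\psi_0\in V_{m+1}$. Thus $V_{m+1}$ is an $\E$-module, and so is
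\[
V_{m,N}=V_{m+1}+\h^m\zeta^{-N}\OO\phi\qquad\text{for each }N\geq0.
\]
Note that $V_{m,0}=V_{m+1}$. Because $W$ is a lattice, $\h^mf\phi\in V_{m,N}$ if and only if $f\in\zeta^{-N}\OO$.

By boundedness and equation~\eqref{eq:open}, we have $x^n\F\subseteq V_{m+1}$ for some $n$. As $\F\subseteq V_m$, this shows that $\F\subseteq V_{m,N}$ for some $N$. Take $N$ minimal, and suppose that $N\geq1$. Then some $\Psi\in\F$ has the form
\[
\Psi=\wh P\psi_0+\h^mf\psi_0+O(\h^{m+1}),
\]
where $\wh P\in\E$ and $f$ has a pole of order exactly $N$. By equation~\eqref{eq:key}, both $\wh L\Psi$ and $\wh L\psi_0$ lie in $\h V_{m,N}$. So does $\wh L\wh P\psi_0$, because $\wh L\E\subseteq\E\wh L+\h\E$. So does the image under $\wh L$ of the error term, which lies in $\h^{m+2}\HH$. Hence $\h^m\wh L(f\psi_0)\in\h V_{m,N}$.

By equation~\eqref{eq:transport} and the fact that $\wh L\psi_0\in\h V_1$, this forces $v(f)\in\zeta^{-N}\OO$. But $v(f)$ has a pole of order $N+1$. This contradiction shows that $N=0$, which completes the induction.
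\end{proof}

\subsection{Proof of the local result}

\begin{proof}[Proof of Proposition~\ref{pr:local}]
We treat the four kinds of point in turn.

{\em Ramification points.} Take $W_q(0)=W$. It contains $\psi$, which is a convergent sum of a bounded family of $\Lambda$-multiples of the $\psi_\ell$. It is stable under $\wh y$ and under multiplication by holomorphic functions of $x$. For $F\in W$, the coefficient of $\h^m\phi$ in $\wh y^nF$ is a sum of terms $\binom nj\,y^{n-j}f_j$, for finitely many $f_j$ independent of $n$. So $e^{\pm\wh y}F=\sum(\pm\wh y)^nF/n!$ is a convergent sum of a bounded family and lies in $W$.

{\em Points outside $\mathcal R$.} Here $\Theta$ is holomorphic, so $\psi\in W_q(0)$. The operator $\partial_x$ raises pole orders by at most $1+\ord_q\dd x$, and the same bound holds for multiplication by $\partial_x\log\chi$. At a point of $\Sigma^\circ$, everything in equation~\eqref{eq:act} is holomorphic. At a pole of $\dd x$, we have $1+\ord_q\dd x\leq0$, and $\partial_xy$ is holomorphic if $y$ is logarithmic. At any other puncture, $y$ is algebraic and $y\,\dd x$ has a pole, so $1+\ord_q\dd x\leq\beta_q$. In each case, the inclusions follow from equation~\eqref{eq:act}.

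{\em Vital points.} With the notation of (T3), write $S=\mu(t\log t-t)+S_0$ with $S_0$ holomorphic, and put
\[
\Gamma=\exp\Big[\frac\mu\h\,\mathcal S(\h\partial_x/\mu)^{-1}(t\log t-t)\Big],\qquad W_q(0)=\OO[[\h]]\,e^{S_0/\h}\,\Gamma.
\]
This lattice contains $\psi$, by (T1) and (T3). The shift $T=e^{\wh y/\mu}$ satisfies $T\Gamma=(t+\frac\h{2\mu})\Gamma$ and preserves $\OO[[\h]]e^{S_0/\h}$. Hence the $W_q(n)=T^{-n}W_q(0)$ are increasing lattices of level $n$, each stable under multiplication by $\OO$. The inclusions hold because $\wh Y=T^\mu$ and $(\alpha_q,\beta_q)=(0,-\mu)$.

{\em Bessel points.} We follow the previous subsection with $r=2$. Now $xy$ is a local coordinate, $e_1$ is holomorphic and $xe_2$ is a unit. Let $\E$ be generated by $\C[[x,\h]]$ and $x\wh y$, and let $W$ be spanned over $\C[[x,\h]]$ by $\psi_0$ and $x\wh y\psi_0$. Equation~\eqref{eq:sys} holds for $k=1$. For $k=2$, we apply the residue theorem to $\xi Q_2$ instead and obtain $\wh y(xU_1)=xe_2\Psi+\h\rho_2$. Therefore,
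\[
\wh L\,\Psi=\h\,(\wh yx\rho_1-\rho_2),\qquad\text{where}\quad\wh L=\wh yx\wh y-\wh yxe_1+xe_2,
\]
and equation~\eqref{eq:key} holds again. The operator $x\wh L$ is monic of order two in $x\wh y$. The vector field $v=x(2y-e_1)\partial_x$ is holomorphic and non-zero. Finally, $\wh L\E\subseteq\E\wh L+\h\E$, since $\wh L-\wh yx\wh y\in\E$, since $[\wh yx\wh y,f(x)]\in\h\E$, and since $[\wh yx\wh y,x\wh y]=\h\,\wh yx\wh y$. These are the only properties of $\wh L$ used in Lemma~\ref{lem:regular}. So $W$ is an $\E$-module containing $\psi$, and $\wh L\psi_0\in\h W$.

Put $W_q(0)=W$. For $n\geq1$, let $W_q(n)$ be spanned over $\C[[x,\h]]$ by $\psi_0,\wh y\psi_0,\ldots,\wh y^n\psi_0$. The relation $\wh L\psi_0\in\h W$ gives $\wh yW_q(0)\subseteq W_q(1)$, and clearly $\wh yW_q(n)\subseteq W_q(n+1)$ for $n\geq1$. Applying $\wh y^j$ to the same relation expresses $\wh y^j\psi_0$ in terms of $\wh y^{j+1}\psi_0$ and $\wh y^{j+2}\psi_0$, modulo $\h W_q(j+2)$. By Nakayama's lemma, $W_q(n)$ is spanned by $\wh y^{n-1}\psi_0$ and $\wh y^n\psi_0$. Their leading terms form a basis of $\zeta^{-n}\OO\phi$ over $\C[[x]]$, so $W_q(n)$ is a lattice of level $n$.
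\end{proof}

\section{Quantum curves in arbitrary genus}\label{sec:global}

\subsection{The module of a wave function}

We prove Theorems~\ref{th:exist} and~\ref{th:limit} for a slightly larger class of series. A {\em Baker--Akhiezer series} is a product $F=\Theta\phi$ such that
\begin{itemize}
\item $\Theta$ is a power series in $\h$ whose coefficients are meromorphic on $\widetilde\Sigma$, with non-zero leading term;
\item $\Theta$ satisfies equation~\eqref{eq:qp} for some $w\in\Lambda^\g$; and
\item $F\in W_q(0)$ for all $q\in\Sigma$.
\end{itemize}
By Proposition~\ref{pr:local}, the wave function is an example. The leading term of $\Theta$ is holomorphic and has the automorphy factors of a theta function, so its divisor $Z$ has degree $\g$. Since $\dd\log(\chi\Theta)$ is single-valued, equation~\eqref{eq:act} shows that $\D$ acts on $\C(\Sigma)[[\h]]\,F$.

Let $E=\sum E_q\,q$ be a divisor supported on the punctures and non-negative at the Bessel points. Define
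\[
M(E)=\big\{fF\ :\ f\in\C(\Sigma)[[\h]]\text{ and }fF\in W_q(E_q)\text{ for all }q\big\}.
\]
We abbreviate $H^k(\Sigma,\OO_\Sigma(E))$ to $H^k(E)$ and write $h^k(E)$ for its dimension.

\begin{lemma}\label{lem:rank}
The map $fF\mapsto f|_{\h=0}$ embeds $M(E)/\h M(E)$ in $H^0(Z+E)$, and $M(E)$ is a free $\Lambda$-module of rank at most $h^0(Z+E)$. The embedding is an isomorphism if $H^1(Z+E)=0$.
\end{lemma}

\begin{proof}
The embedding comes from the definition of a lattice. Since $M(E)$ is torsion-free and $\h$-adically separated, lifts of a basis of $M(E)/\h M(E)$ form a basis over $\Lambda$.

Now let $H^1(Z+E)=0$. Suppose that $f=f_0+\cdots+\h^{m-1}f_{m-1}$ satisfies all of the local conditions modulo $\h^m$. At each $q$, there is a Laurent series $g_q$ such that $f+\h^mg_q$ satisfies the condition modulo $\h^{m+1}$. It may be altered by any local section of $\OO_\Sigma(Z+E)$, and we may take $g_q=0$ for all but finitely many $q$. The vanishing of $H^1$ provides $f_m\in\C(\Sigma)$ with these principal parts. So every element of $H^0(Z+E)$ lifts to $M(E)$.
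\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{th:exist}]
Let $(X)_\infty$ be the polar divisor of $X$. Its degree $d$ is the height of $\Delta$. Put $E=E_\Delta+\iota\,(X)_\infty$ and $\Delta'=\Delta+[0,\iota]\times\{0\}$. By Proposition~\ref{pr:local}, we have $\wh X^i\wh Y^jF\in M(E)$ for every lattice point $(i,j)\in\Delta'$.

Each of the $d+1$ rows of $\Delta'$ has $\iota$ more lattice points than the corresponding row of $\Delta$. So $\Delta'$ has $2\iota+b+\iota d$ lattice points. On the other hand, equation~\eqref{eq:pick} gives $\deg(Z+E)>2\g-2$, and the Riemann--Roch theorem yields
\[
h^0(Z+E)=\deg E+1=2\iota+b+\iota d-1.
\]
By Lemma~\ref{lem:rank}, there is a non-trivial $\Lambda$-linear relation among the $\wh X^i\wh Y^jF$. After dividing by a power of $\h$, we may assume that its semi-classical limit is non-zero. This limit vanishes on $C$, so it equals $cA$ for some $c\in R$. Comparing the heights and widths of the Newton polygons shows that $c$ is a polynomial in $X$ of degree at most $\iota$.
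\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:limit}]
Let $\mathcal G$ consist of $1$, $X$, $Y$ and whichever of $X^{-1}$, $Y^{-1}$ lie in $R$. The least upper bound of their polar divisors is $D=\sum_q\max(|\alpha_q|,|\beta_q|)\,q$. The corresponding operators map $M(kD)$ into $M((k+1)D)$. So $M=\bigcup_{k\geq0}M(kD)$ is a $\D$-module, and Lemma~\ref{lem:rank} gives
\[
M/\h M=H^0(\Sigma^\circ,\OO_\Sigma(Z)).
\]
We first show that $\Q=M/\D F$ is finite-dimensional over $\C$.

The span of $\mathcal G$ is a base-point-free subspace of $H^0(D)$. Serre vanishing, applied to the kernel of $\OO_\Sigma^{\oplus\mathcal G}\to\OO_\Sigma(D)$, shows that $\mathcal G\cdot H^0(Z+kD)$ spans $H^0(Z+(k+1)D)$ for large $k$. By Lemma~\ref{lem:rank} and Nakayama's lemma, $M((k+1)D)\subseteq\D M(kD)$ for large $k$. Hence $M$ is finitely generated over $\D$.

The functions in $\mathcal G$ map $\Sigma$ birationally onto a projective curve of degree $\deg D$. By the Hilbert polynomial of this curve, the products of $k$ elements of $\mathcal G$ span a space of dimension $k\deg D+O(1)$ in $\C(\Sigma)$. So $\D F\cap M(kD)$ has rank at least $k\deg D-O(1)$, while $M(kD)$ has rank $k\deg D+1$ for large $k$. It follows that $\Q[\h^{-1}]$ is finite-dimensional over $\C((\h))$.

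However, $\D[\h^{-1}]$ has no non-zero finite-dimensional module. Depending on the types of $x$ and $y$, one of the following relations holds.
\[
[\wh y,\wh x]=\h,\qquad\wh X^{-1}\wh y\wh X=\wh y+\h,\qquad\wh Y\wh x\wh Y^{-1}=\wh x+\h,\qquad\wh Y\wh X=e^\h\wh X\wh Y
\]
Taking traces in the first three cases, or determinants in the last, forces the dimension to be zero. Thus $\Q[\h^{-1}]=0$, and finite generation gives $\h^n\Q=0$ for some $n$. Furthermore,
\[
\Q/\h\Q=H^0(\Sigma^\circ,\OO_\Sigma(Z))\big/\big(R/(A)\big).
\]
This is a finite-dimensional $R$-module whose length at $s$ is $\delta_s+\nu_s$, by the definition of $\delta_s$. Each $\h^k\Q/\h^{k+1}\Q$ is a quotient of it, so $\Q$ is finite-dimensional.

Now let $\mathcal I\subseteq R$ be the ideal of semi-classical limits of operators that annihilate $F$, so that $\D F/\h\D F=R/\mathcal I$. Since $\mathcal I\subseteq(A)$, we may write $\mathcal I=A\cdot\mathcal J$. The map $R/\mathcal I\to M/\h M$ has kernel $(A)/\mathcal I\cong R/\mathcal J$. As $M$ has no $\h$-torsion, the snake lemma identifies this kernel with $\ker(\h\colon\Q\to\Q)$. The kernel and cokernel of an endomorphism of a module of finite length have the same composition factors. So $R/\mathcal J$ and $\Q/\h\Q$ have the same length at every point, as required.

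Finally, suppose that an infinite series $\sum\h^m\wh A_m$ annihilates $F$, and let $\wh A$ be its truncation to $m\leq n$. Then $\wh AF$ lies in $M$ and is divisible by $\h^{n+1}$, so $\wh AF\in\h^{n+1}M\subseteq\h\D F$. Writing $\wh AF=\h\wh PF$, we obtain an annihilator $\wh A-\h\wh P\in\D$ with the same semi-classical limit.
\end{proof}

\begin{remark}
The bound $\deg c\leq\iota$ is optimal. If $\g=\iota$ and $w$ is generic, then $Z$ consists of $\iota$ points of $\Sigma^\circ$ with distinct values of $X$. By Theorem~\ref{th:limit}, the polynomial $c$ vanishes at all of these values. For a singular example, the nodal cubic $y^2=(x-1)^2(x+2)$ has $\iota=1$, and the two theorems force $c$ to be a multiple of $x-1$. This agrees with the apparent singularity of the Painlev\'e~I quantum curve of Iwaki and Saenz~\cite{IS}.
\end{remark}

\section{Canonical quantum curves and applications}\label{sec:app}

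\subsection{Canonical wave functions}\label{sec:can}

Fix an effective divisor $Z_*$ of degree $\g$ supported on the poles of $\dd x$. Consider divisors $Z=z_1+\cdots+z_\g$ near $Z_*$. Recall that $Z$ is {\em non-special} if $h^0(Z)=1$, and that such divisors are dense.

\begin{proposition}\label{pr:can}
There are Baker--Akhiezer series $F_Z$ with parameters $w(Z)$, whose coefficients depend holomorphically on $z_1,\ldots,z_\g$, such that $F_Z/\phi$ vanishes along $Z$ to all orders in $\h$. If $Z$ is non-special, then $F_Z$ equals the wave function with parameter $w(Z)$, up to a unit of $\Lambda$.
\end{proposition}

\begin{proof}
Choose $w'\in\C^\g$ such that $\theta(w'+u(z))$ does not vanish at $z_0$, and let $Z'$ be its divisor. Choose an integral chain $\sigma$ with boundary $Z-Z'$ that varies continuously with the $z_i$. Then
\[
\vartheta(z)=\theta(w'+u(z))\,\exp\int_{z_0}^z\!\int_\sigma B
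\]
has divisor $Z$ and satisfies equation~\eqref{eq:qp} with parameter $w'-\int_\sigma\dd u$. We look for
\[
F_Z=\vartheta\,\phi\,\exp\sum_{m\geq1}\h^mf_m,
\]
where $f_m(z_0)=0$ and $\dd f_m$ is a differential on $\Sigma$ with poles only in $\mathcal R$, no residues and no $\mathcal A$-periods.

At $q\in\mathcal R$, the function $\vartheta$ is a unit and $W_q(0)$ is a lattice of level $0$. So once $f_1,\ldots,f_{m-1}$ are known, the condition $F_Z\in W_q(0)+\h^{m+1}\HH_q$ holds for exactly one choice of the principal part of $f_m$ at $q$. These principal parts determine $f_m$. They are polynomials in $1/\vartheta(q)$ and finitely many Laurent coefficients of the earlier data, so they are holomorphic in the $z_i$. The result is a Baker--Akhiezer series with
\[
w_j(Z)=w_j'-\int_\sigma\dd u_j-\frac1{2\pi\ii}\sum_{m\geq1}\h^m\oint_{\mathcal B_j}\dd f_m.
\]

Let $Z$ be non-special. By Riemann's theorem~\cite[Section~VI.3]{FK}, the function $\theta(w(Z)|_{\h=0}+u(z))$ is not identically zero. The wave function with parameter $w(Z)$ has the same multipliers as $F_Z$. By Proposition~\ref{pr:local}, it lies in the module $M(0)$ attached to $F_Z$. This module is generated by $F_Z$, by Lemma~\ref{lem:rank}.
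\end{proof}

The {\em canonical wave function} is $\psi_*=F_{Z_*}$, and we put $w_*=w(Z_*)$. If $Z_*$ is non-special, as it always is for $\g\leq1$, then $\psi_*$ is the wave function at $w_*$, up to normalisation. Otherwise, the leading theta function vanishes identically at $w_*$, and $\psi_*$ is the coefficientwise limit of normalised wave functions as $Z\to Z_*$.

\begin{remark}
Take $\Pi=p$ and $Z_*=\g\,p$. Up to a factor independent of $w$, the value of $\psi/\phi$ at $p$ is the closed non-perturbative partition function. It vanishes at $w(Z)$ when $Z$ is non-special and contains $p$. Letting such divisors tend to $Z_*$, we see that it vanishes at $w_*$. This is the condition that Guo and Zhang impose on their canonical vanishing point~\cite{GZ}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:can}]
We use the modules $M(E)$ attached to $F=\psi_*$. All $\nu_s$ vanish, so part~(a) follows from Theorem~\ref{th:limit}, which was proved for all Baker--Akhiezer series.

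For part~(b), note that $\psi_*\in M(-Z_*)$ by construction. Hence $\wh X^i\wh Y^j\psi_*\in M(E_\Delta-Z_*)$ for each of the $\iota+b$ lattice points of $\Delta$. By Lemma~\ref{lem:rank} and equation~\eqref{eq:pick}, this module has rank at most
\[
h^0(E_\Delta)=2\iota+b-1-\g=\iota+b-1.
\]
So some operator supported on $\Delta$, with non-zero semi-classical limit, annihilates $\psi_*$. The limit is divisible by $A$ and supported on $\Delta$, so it is a constant multiple of $A$.

For part~(c), let $K=\sum(h_q-1)\,q$, summed over the $b$ punctures. It has degree $2\g-2$, so we may take the base divisor to be
\begin{equation}\label{eq:base}
\Pi=Z_*-\tfrac12K.
\end{equation}
Fix a puncture $q$ and drop it from the notation. Choose $\zeta$ with $X=\zeta^{-\alpha}$, so that $y-\frac\beta\alpha x$ is holomorphic and $e^{j\wh y}$ sends $\zeta$ to $e^{-j\h/\alpha}\zeta$. By the residue formula for $\dd\log\chi$ and equation~\eqref{eq:base}, $\psi_*$ is $e^{S/\h}\zeta^{h/2}$ times a unit of $\OO[[\h]]$. Using $e^{i\wh x+j\wh y}=e^{ij\h/2}\wh X^i\wh Y^j$, we obtain
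\[
e^{i\wh x+j\wh y}\,\psi_*=X^iY^j\,\exp\Big[\frac{j\h}{2\alpha}\,(i\alpha+j\beta-h)\Big]\,\big(1+O(\zeta)\big)\,\psi_*.
\]
The exponential equals $1$ for the monomials with a pole of the maximal order $h$. Since $A$ vanishes on $C$, the operator $\wh A_0=\sum A_{ij}e^{i\wh x+j\wh y}$ therefore satisfies $\wh A_0\psi_*=O(\zeta^{1-h})\,\psi_*$. This holds at every puncture, so $\wh A_0\psi_*\in M(K-Z_*)$.

The same module contains $e^{i\wh x+j\wh y}\psi_*$ for the $\g$ interior points $(i,j)$. The corresponding monomials are linearly independent on $C$, since no non-zero multiple of $A$ is supported in the interior of $\Delta$. As $h^0(K)\leq\g$, they form a basis of $H^0(K)$. By Lemma~\ref{lem:rank}, these $\g$ elements form a basis of $M(K-Z_*)$. Expanding $-\wh A_0\psi_*$ in this basis gives the $c_{ij}$, which are divisible by $\h$ because $\wh A_0\psi_*$ is.
\end{proof}

\subsection{Hypermaps}

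Consider the curve $x=z^{a-1}+\frac1z$, $y=z$ with $a\geq2$, and let $\Pi$ be the point $z=0$. By~\cite{DOPS}, its wave function is a constant multiple of the hypermap partition function $Z^{[a]}(x,-\h)$ of~\cite{DM}. Here $\iota=0$, so Theorem~\ref{th:exist} gives a quantum curve supported on $\Delta$.

To identify it, put $G=(\wh y^a-\wh x\wh y+1)\psi\in M$. At $z=0$, we have $\wh y\psi=(x^{-1}+O(z^2))\,\psi$ and $\wh y^a\psi=O(z)\,\psi$, so $G/\psi$ vanishes there. At $z=\infty$, the quantum terms in equation~\eqref{eq:act} are smaller than the classical one by a factor $z^{-a}$, so $G/\psi=z^a-xz+1+O(1)=O(1)$. Thus $G\in M(-\Pi)$, which is zero by Lemma~\ref{lem:rank}. This recovers the theorem of Do and Manescu.

The picture changes once unmarked faces are allowed. Hypermaps with hyperedges of size at most $a$ and unmarked faces of perimeter at most $m$ are governed by spectral curves of the two-matrix model~\cite{CEO,DOPS}, which have the form
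\[
x=\frac1z+\sum_{k=0}^{a-1}p_kz^k,\qquad y=\kappa z+\sum_{k=0}^{m-1}p_k'z^{-k}.
\]
Suppose that $(a-1)(m-1)\geq2$, that $\kappa\,p_{a-1}\,p_{m-1}'\neq0$, and that $\dd x$ and $\dd y$ have no common zero in $\C^*$. In $\mathbb P^1\times\mathbb P^1$, the two punctures give smooth transverse branches through $(\infty,\infty)$. So the parametrisation is birational, and the image has arithmetic genus $(a-1)(m-1)$ with one node at infinity. The polygon $\Delta$ has vertices $(0,0)$, $(m,0)$, $(m-1,a-1)$ and $(0,a)$. Therefore,
\[
\sum_{s\in C}\delta_s=\iota=(a-1)(m-1)-1>0.
\]
Theorem~\ref{th:exist} gives an equation of order $a$ whose extra factor has degree at most $(a-1)(m-1)-1$. Theorem~\ref{th:limit} shows that $\mathcal J$ has exactly this colength, so no annihilating operator has semi-classical limit $A$.

Two limitations of our results remain. They do not cover multiple zeroes of $\dd x$ at which $y$ has a pole but $y\,\dd x$ does not, although some such curves are treated in~\cite{BE17}. They are also statements about formal series in $\h$, and say nothing about the summability of the coefficients.

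\end{document}
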